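\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem*{defi}{Definition}
\newcommand{\Hom}{\textup{Hom}}
\newcommand{\Mod}{\textup{Mod}}
\newcommand{\SL}{\textup{SL}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fL}{\mathfrak{L}}

\title[Differential invariants on graph connections]{Differential invariants of isomonodromy systems and of mapping class groups on graph connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the symplectic form is the only differential invariant of the mapping class group on the moduli space of flat $G$-connections on a surface, with $G$ a complex simple group. This holds for closed surfaces of genus at least two, for generic boundary conditions, and for all non-central boundary conditions when $G=\SL_2$ and the surface is a sphere with at least five holes. It follows that the Garnier systems in at least two variables, and the generic Schlesinger systems of every rank, have the largest possible Galois groupoid.

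For compact connected groups the same method proves Goldman's conjecture on invariant measurable differential forms. It also decides Andersen's conjecture on invariant differential operators, and shows that for simple groups there is no invariant star product.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{}\label{1-1}
Let $\Sigma$ be a compact connected oriented surface of genus $g$, with $n\geq 1$ boundary components and fundamental group $\pi$. Let $G$ be a simply connected complex simple algebraic group. The surface retracts onto a graph with one vertex and edge set $E$, so that $\Hom(\pi,G)$ is the space $G^E$ of {\it graph $G$-connections}.

For a tuple $\mathbf{C}=(C_1,\ldots,C_n)$ of conjugacy classes, let $\mathcal{R}_{\mathbf{C}}\subseteq G^E$ consist of the $\rho$ whose $i$th boundary holonomy lies in $C_i$ for all $i$. Let $X=X_{\mathbf{C}}$ be the set of conjugacy classes of those $\rho\in\mathcal{R}_{\mathbf{C}}$ whose image lies in no proper parabolic subgroup and has the centre of $G$ as its centraliser. It is a smooth algebraic variety with a symplectic form $\omega$, see \cite{G1,GHJW,FR}. The mapping class group $\Mod(\Sigma)$, which fixes the boundary pointwise, acts on $X$ preserving $\omega$. In this paper we ask what other geometric structures it preserves.

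\subsection{}\label{1-2}
Let $J_kX$ be the bundle of $k$-jets at $0$ of local biholomorphisms $(\mathbb{C}^{\dim X},0)\rightarrow X$. Transformations and vector fields on $X$ have natural prolongations to $J_kX$. A {\it differential function} is a meromorphic function on some $J_kX$ which, over small charts of $X$, is a quotient of polynomials in the jet coordinates with holomorphic coefficients. Meromorphic tensor fields, distributions and affine connections are all encoded by differential functions.

We call a differential function {\it symplectic} if it is annihilated by the prolongation of every local holomorphic Hamiltonian vector field. Examples are the Taylor coefficients of the pullback of $\omega$.

\subsection{}\label{1-3}
Our main theorem says that there are no further invariants.
\begin{thm}
Suppose that we are in one of the following three cases:
\begin{enumerate}
\item[\textup{(a)}] $g\geq 2$, $n=1$ and $C_1$ is central,
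\item[\textup{(b)}] $3g-3+n\geq 1$ and $\mathbf{C}$ is a tuple of regular semisimple classes outside a proper Zariski closed set, which depends only on $G$, $g$ and $n$,
\item[\textup{(c)}] $G=\SL_2$, $g=0$, $n\geq 5$ and the $C_i$ are arbitrary non-central classes.
\end{enumerate}
Then every $\Mod(\Sigma)$-invariant differential function on $X_{\mathbf{C}}$ is symplectic.
\end{thm}
Case (a) describes flat bundles, of any topological type, on a closed surface.

\subsection{}\label{1-4}
For $g=0$ and $G=\SL_\ell$ the action of $\Mod(\Sigma)$ is the nonlinear monodromy of the {\it Schlesinger system}
\[
dA_i=\sum_{j\not=i}[A_j,A_i]\,d\log(t_i-t_j),\qquad A_1+\cdots+A_n=0,
\]
taken modulo conjugation and with the eigenvalues of the $A_i\in\mathfrak{sl}_\ell$ (the {\it exponents}) fixed. For $\ell=2$ one obtains the {\it Garnier system} in $n-3$ variables, which for $n=4$ is the sixth Painlev\'e equation.

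The question whether such equations can be reduced to simpler ones goes back to Painlev\'e and Drach. In Malgrange's formulation \cite{Ma,Ca} it asks for the {\it Galois groupoid}, the pseudogroup defined by the rational differential invariants of the system. The symplectic form is such an invariant, so the transverse Lie algebra of the groupoid consists of Hamiltonian vector fields.
\begin{cor}
The transverse Lie algebra of the Galois groupoid consists of all Hamiltonian vector fields for the Garnier systems with $n\geq 5$ and arbitrary exponents, and for the Schlesinger systems with $\ell\geq 2$, $n\geq 4$ and generic exponents.
\end{cor}
In particular these systems have no nontrivial invariant rational distribution on their phase space, so they do not map rationally onto a system of smaller positive order. They have no invariant rational affine connection either.

Casale \cite{Ca} computed the groupoid of the first Painlev\'e equation. Cantat \& Loray \cite{CL} treated the sixth equation, where the Picard parameters form an exception, and Casale \& Davy \cite{CD} treated the Painlev\'e equations with very general parameters. In all these cases the phase space has dimension two. We know of no earlier determination of the groupoid for isomonodromy systems of higher order. We do not discuss irreducibility in the sense of Nishioka and Umemura, nor special exponents when $\ell>2$.

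\subsection{}\label{1-5}
Now let $K$ be a compact connected Lie group, and let $\fz$ be the centre of its Lie algebra $\mathfrak{k}$. Let $\overline{\Sigma}$ be a closed oriented surface of genus $g\geq 2$, and put $H:=H^1(\overline{\Sigma},\mathbb{R})$. Let $M$ be the smooth part of a connected component of $\Hom(\pi_1\overline{\Sigma},K)/K$. Every invariant symmetric bilinear form $\mathbb{B}$ on $\mathfrak{k}$ defines an invariant $2$-form $\omega_{\mathbb{B}}$ on $M$, which is symplectic when $\mathbb{B}$ is nondegenerate \cite{G1}.
\begin{thm}
\hfill
\begin{enumerate}
\item[\textup{(a)}] The algebra of $\Mod(\overline{\Sigma})$-invariant measurable differential forms on $M$ is generated by the symplectic forms $\omega_{\mathbb{B}}$.
\item[\textup{(b)}] The algebra of differential operators on $M$ commuting with $\Mod(\overline{\Sigma})$ is isomorphic to $S(H\otimes\fz)^{\textup{Sp}(H)}$. It consists of the scalars if and only if $\dim\fz\leq 1$.
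\item[\textup{(c)}] If $\mathfrak{k}$ is simple, then $M$ has no $\Mod(\overline{\Sigma})$-invariant star product with bidifferential coefficients.
\end{enumerate}
\end{thm}

\subsection{}\label{1-6}
Part (a) is Goldman's conjecture \cite[Conj. 2.2]{G4}, read on each connected component. In degree zero it is the ergodicity theorem of Goldman \cite{G3} and Pickrell \& Xia \cite{PX}, which we use. Andersen conjectured that all the operators in (b) are scalars \cite[Conj. 2.3]{G4}. On each component this is therefore true for semisimple $K$ and for $\textup{U}(\ell)$, and false when $\dim\fz\geq 2$.

Andersen \cite{An} also showed that an invariant star product exists if a certain cohomological condition holds. Part (c) answers the existence question in the negative. It does not conflict with the invariance of the skein product (see \cite{CM}), whose coefficients are not required to be bidifferential. The infinitesimal dynamics of some subgroups of mapping class groups has recently been studied for $K=\textup{SU}(2)$ in \cite{FGLM}.

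\subsection{}\label{1-7}
The plan of the proof has a parallel in the work of Reshetikhin \& Stokman \cite{RS} on quantum spin systems on graph connections. To show that an algebra of operators is as large as possible, they decompose with respect to commuting Hamiltonians attached to the edges. This turns the problem into irreducibility statements on small pieces of the graph, which follow from a theorem of Harish-Chandra and Lepowsky \& McCollum \cite{LM}.

We work with a Poisson algebra. The commuting Hamiltonians are the logarithms of the eigenvalues of the holonomy along a curve, as in the classical superintegrable systems of \cite{AR}. Decomposing under their flows amounts to the root space decomposition, and the small pieces are graphs with two or three edges. The theorem from \cite{LM} has a loose analogue in an irreducibility statement for the group generated by a maximal torus and a Coxeter element (\S\ref{3-1}).

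Three ideas have earlier sources. The passage from Dehn twists to Hamiltonian flows is due to Goldman \cite{G3}, see also \cite{GX}. Cantat \& Loray \cite{CL} bounded the Galois groupoid from below by the nonlinear monodromy. Katzarkov, Pantev \& Simpson \cite{KPS} tested the size of the monodromy at special monomial representations.

\subsection{}\label{1-8}
The paper is organised in the following way.

In {\it Section \ref{2}} we give a criterion for several commuting families of Hamiltonians to generate all jets of Hamiltonians (Proposition \ref{2-6}).

In {\it Section \ref{3}} we make the two local computations in $G$ needed to apply it.

In {\it Section \ref{4}} we recall the twist flows on graph connections and their relation to Dehn twists.

In {\it Section \ref{5}} we verify the criterion at generic points of $X$ (Proposition \ref{5-1}).

In {\it Section \ref{6}} we prove Theorem \ref{1-3} and Corollary \ref{1-4}, and in {\it Section \ref{7}} we prove Theorem \ref{1-5}.

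\vspace{.5cm}
\noindent
{\bf Conventions:} We fix a maximal torus $T\subset G$ with Lie algebra $\ft\subset\fg$ of dimension $r$, root system $R$ and maximal compact subgroup $T_c$. The value of a character $\alpha$ at $t\in T$ is $t^\alpha$. We call $t$ a {\it generator} if its powers are Zariski dense in $T$, which means that distinct characters take distinct values at $t$. Orthogonality in $\fg$ refers to a fixed nondegenerate invariant form $(\cdot,\cdot)$. For $y\in G$ we write $yv$ for $\textup{Ad}(y)v$, and $\fg^y$ for the space of fixed vectors. Curves are simple closed curves up to isotopy, and we denote them by elements of $\pi$ representing them.

\section{Dense Lie algebras of Hamiltonians}\label{2}
In this section $X$ is any complex symplectic manifold of positive dimension and $x\in X$. We write $\mathcal{O}$ for the Poisson algebra of holomorphic germs at $x$, $\fm$ for its maximal ideal, and $V:=\fm/\fm^2$.

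\subsection{}\label{2-1}
The bracket induces a symplectic form on $V$, and hence a Poisson bracket with constant coefficients on $S(V)$. Let $\fL\subseteq\mathcal{O}$ be a Lie subalgebra containing the constants. Denote by $\fL_k$ the image of $\fL\cap\fm^k$ in $\fm^k/\fm^{k+1}=S^kV$. Then
\[
\{\fL_k,\fL_l\}\subseteq\fL_{k+l-2}\qquad (k,l\geq 1).
\]
We say that $\fL$ is {\it dense} if $\fL_k=S^kV$ for all $k$. In that case every finite jet of a function at $x$ is the jet of an element of $\fL$.

\subsection{}\label{2-2}
The next lemma is a familiar step in Cartan's classification of infinite pseudogroups, cf. \cite{SS}.
\begin{lem}
If $\fL_1=V$, $\fL_2=S^2V$ and $\fL_3\not=0$, then $\fL$ is dense.
\end{lem}
\begin{proof}
Each $S^kV$ is an irreducible module over $S^2V\simeq\mathfrak{sp}(V)$, and $\fL_k$ is a submodule. Hence $\fL_3=S^3V$. If $\fL_k=S^kV$ with $k\geq 3$, then $\fL_{k+1}\supseteq\{S^3V,S^kV\}\not=0$, so $\fL_{k+1}=S^{k+1}V$.
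\end{proof}

\subsection{}\label{2-3}
We will assemble $\fL_2$ from smaller pieces.
\begin{lem}
Let $U,U'\subseteq V$ be subspaces with $\{U,U'\}\not=0$. If $\fL_2$ contains $S^2U$ and $S^2U'$, then it contains $S^2(U+U')$.
\end{lem}
\begin{proof}
We have $\{u^2,u'^2\}=4\{u,u'\}uu'$. So $uu'\in\fL_2$ for a dense set of pairs $(u,u')\in U\times U'$, and therefore for all pairs.
\end{proof}

\subsection{}\label{2-4}
A {\it commuting family} is a holomorphic germ $\theta:(X,x)\rightarrow\ft$ whose components Poisson commute. For small $\eta\in\ft$ let $\phi_\eta$ be the time one flow of the Hamiltonian $(\eta,\theta)$. Let $\vartheta_1,\ldots,\vartheta_r\in\fm$ be the components of $\theta-\theta(x)$ in an orthonormal basis, and set
\[
\partial_i:=\{\vartheta_i,\cdot\},\qquad Q:=\tfrac{1}{2}\sum_i\vartheta_i^2,\qquad D:=\{Q,\cdot\}=\sum_i\vartheta_i\partial_i.
\]
Since $\partial_i\vartheta_j=0$, we have
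\begin{equation}\label{Dk}
D^kf=\sum_{i_1,\ldots,i_k}\vartheta_{i_1}\cdots\vartheta_{i_k}\,\partial_{i_1}\cdots\partial_{i_k}f\in\fm^k\qquad (f\in\mathcal{O}).
\end{equation}
The class of $D^kf$ in $S^kV$ is thus $k!\,f_k(d\vartheta_1,\ldots,d\vartheta_r)$, where $f_k$ is the homogeneous term of degree $k$ in the Taylor series of $\eta\mapsto f(\phi_\eta x)$.

The flow $\psi_s$ of $Q$ fixes $x$ and is given by $\psi_s(y)=\phi_{s(\theta(y)-\theta(x))}(y)$. By \eqref{Dk} the operator $D$ is nilpotent on $\mathcal{O}/\fm^{k+1}$. Hence the $k$-jet of $\psi_s$ at $x$ is polynomial in $s$.

\subsection{}\label{2-5}
The interaction of two commuting families will be measured as follows.
\begin{defi}
A holomorphic germ $\Theta:(\ft,0)\rightarrow\ft$ is nondegenerate if
\begin{enumerate}
\item[\textup{(i)}] $d\Theta(0)\not=0$,
\item[\textup{(ii)}] $\Theta$ is not a polynomial of degree at most two,
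\item[\textup{(iii)}] $P\Theta\not=0$ for every nonzero homogeneous second order differential operator $P$ on $\ft$ with constant coefficients.
\end{enumerate}
\end{defi}
Each condition asks that some member of a fixed set of polynomials in the Taylor coefficients of $\Theta$ is nonzero. Conditions (ii) and (iii) only involve coefficients of order at least two. Nondegeneracy is preserved by linear automorphisms of the source and affine automorphisms of the target.

\subsection{}\label{2-6}
Let $\mathcal{C}$ be the vertex set of a finite connected graph with at least one edge. For $\gamma\in\mathcal{C}$ let $\theta_\gamma$ be a commuting family, with associated $\phi^\gamma_\eta$ and $Q_\gamma$. Put
\[
\Theta_{\gamma\delta}(\eta):=\theta_\delta(\phi^\gamma_\eta x).
\]
\begin{prop}
Assume that
\begin{enumerate}
\item[\textup{(A)}] the components of the $d\theta_\gamma(x)$ \textup{(}$\gamma\in\mathcal{C}$\textup{)} span $V$,
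\item[\textup{(B)}] $\Theta_{\gamma\delta}$ is nondegenerate for every ordered pair of adjacent vertices.
\end{enumerate}
Then each $\theta_\gamma$ is a submersion at $x$. Moreover, a Lie subalgebra $\fL\subseteq\mathcal{O}$ is dense as soon as it contains the constants and the components of all $\theta_\gamma$, and is stable under all $\{Q_\gamma,\cdot\}$.
\end{prop}
\begin{proof}
Fix $\gamma$ and an adjacent vertex $\delta$. If $(\xi,d\theta_\gamma(x))=0$, then $\phi^\gamma_{s\xi}$ fixes $x$, so the derivative of $\Theta_{\gamma\delta}$ in the direction $\xi$ vanishes identically. By (iii) we get $\xi=0$. Hence the components of $d\theta_\gamma(x)$ form a basis of a subspace $U_\gamma\subseteq V$, and we identify $S(U_\gamma)$ with the polynomials on $\ft$.

By (A) we have $\fL_1=V$, so $\bigoplus_k\fL_k$ is stable under all derivations of $S(V)$ with constant coefficients. Let $\Theta_k$ be the term of degree $k$ of $\Theta_{\gamma\delta}$. Applying \S\ref{2-4} to $f=(\xi,\theta_\delta)$ shows that $(\xi,\Theta_k)\in\fL_k$ for all $\xi\in\ft$. So $\fL_2$ contains all partial derivatives of order $k-2$ of these polynomials, for all $k\geq 2$.

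A linear functional on $S^2U_\gamma$ is an operator $P$ as in (iii). If it vanishes on these derivatives, then $P\Theta_k=0$ for all $k$, and $P=0$. Therefore $S^2U_\gamma\subseteq\fL_2$. In the same way (ii) gives $\fL_3\not=0$.

Finally, (i) says that $\{U_\gamma,U_\delta\}\not=0$. Since the graph is connected, Lemma \ref{2-3} and (A) give $\fL_2=S^2V$. Now apply Lemma \ref{2-2}.
\end{proof}

\section{Local irreducibility and nondegeneracy}\label{3}
This section only concerns the group $G$. Lemma \ref{3-2} will be responsible for condition (A), and Proposition \ref{3-4} for condition (B).

\subsection{}\label{3-1}
Let $c$ be a Coxeter element of the Weyl group and $h$ its order. We use the following classical facts, see \cite{Ko}. The element $c$ fixes no nonzero vector of $\ft$. It has an eigenvector with eigenvalue $\zeta=e^{2\pi i/h}$ on which no root vanishes. It has $r$ orbits in $R$, each of size $h$. The inverse of $c$ is again a Coxeter element, and $h\geq 3$ when $r\geq 2$.

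A {\it Coxeter lift} is an element $w$ of the normaliser of $T$ representing a Coxeter element $c$. It is semisimple, since $w^h\in T$. For a $c$-orbit $O\subseteq R$, the sum $\fg_O$ of the corresponding root spaces is an irreducible module over the group generated by $T$ and $w$. As $w$ permutes these root spaces cyclically, $\fg_O^w$ has dimension at most one. But $\dim\fg^w\geq r$ and $\ft^w=0$. Hence $w$ is regular, and $\fg^w$ has a basis
\[
e_O=\sum_{\alpha\in O}e_\alpha
\]
indexed by the orbits, in which every $e_\alpha$ is a nonzero root vector.

\subsection{}\label{3-2}
Let $w$ be a Coxeter lift and $t\in T$ a generator.
\begin{lem}
Let $v,v'\in\fg$.
\begin{enumerate}
\item[\textup{(a)}] If $v\perp\fg^{wt^m}$ for all $m\in\mathbb{Z}$, then $v\in\ft$.
\item[\textup{(b)}] Let $r\geq 2$ and $y_m:=w^2t^mw^{-1}t^{-m}$. If $v+w^2t^mv'\perp\fg^{y_m}$ for all $m\in\mathbb{Z}$, then $v,v'\in\ft$.
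\end{enumerate}
\end{lem}
\begin{proof}
(a) The map $s\mapsto c^{-1}(s)s^{-1}$ is an isogeny of $T$. So $t=c^{-1}(s)s^{-1}$ for a generator $s$, and $wt^m=s^mws^{-m}$. The assumption becomes
\[
\sum_{\alpha\in O}s^{m\alpha}(v,e_\alpha)=0
\]
for all $m$ and $O$. The numbers $s^\alpha$ are distinct, so $(v,e_\alpha)=0$ for all $\alpha\in R$.

(b) With the generator $s:=c(t)$ we have $y_m=s^{-m}ws^m$ and $w^2t^m=c(s)^mw^2$. Pairing with $s^{-m}e_O$ gives
\[
\sum_{\alpha\in O}s^{-m\alpha}(v,e_\alpha)+\sum_{\alpha\in O}s^{-m(\alpha+c^{-1}\alpha)}(w^2v',e_\alpha)=0.
\]
It suffices to show that the $2h$ characters $\alpha$ and $\alpha+c^{-1}\alpha$ ($\alpha\in O$) are distinct. Up to a common nonzero factor, their values on the eigenvector from \S\ref{3-1} are $\zeta^j$ and $(1+\zeta)\zeta^j$ ($0\leq j<h$). These are distinct because $(1+\zeta)^h=-(2\cos(\pi/h))^h$ is negative.
\end{proof}

\subsection{}\label{3-3}
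Near a regular semisimple element of $G$ there is a holomorphic map $\theta$ to $\ft$ such that $y$ is conjugate to $\exp\theta(y)$. It is unique up to the affine Weyl group. Its derivatives are regular functions on the finite \'etale cover of the regular semisimple locus on which $y$ is diagonalised.

For $\alpha>0$ choose an $\mathfrak{sl}_2$-triple $(E_\alpha,\alpha^\vee,F_\alpha)$. If $s=\exp\sigma\in T$ is regular, then
\begin{equation}\label{pert}
\theta\Bigl(\exp\bigl(\textstyle\sum_\alpha x_\alpha F_\alpha\bigr)\exp\bigl(\sum_\alpha y_\alpha E_\alpha\bigr)s\Bigr)=\displaystyle\sigma+\sum_{\alpha>0}\frac{x_\alpha y_\alpha}{s^\alpha-1}\,\alpha^\vee+\cdots,
\end{equation}
up to terms of degree at least three in the $x_\alpha,y_\alpha$. Indeed, the left hand side is invariant under conjugation by $T$, so the $x_\alpha y_\alpha$ are the only monomials of degree one or two that can occur. The coefficient of $x_\alpha y_\alpha$ is found in semisimple rank one, from
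\[
\textup{tr}\left(\begin{pmatrix}1&0\\ x&1\end{pmatrix}\begin{pmatrix}1&y\\ 0&1\end{pmatrix}\begin{pmatrix}\lambda&0\\ 0&\lambda^{-1}\end{pmatrix}\right)=\lambda+\lambda^{-1}+xy\lambda^{-1}.
\]

\subsection{}\label{3-4}
The following two germs will describe a one-holed torus and a four-holed sphere.
\begin{prop}
There exist $y,y',y''\in G$, with $y$ and $y'y''$ regular semisimple, such that
\[
\eta\mapsto\theta\bigl(y\exp\eta\bigr)\qquad\textup{and}\qquad\eta\mapsto\theta\bigl(y'\exp(\eta)\,y''\exp(-\eta)\bigr)
\]
are nondegenerate.
\end{prop}
\begin{proof}
Put $u_-:=\exp(\epsilon\sum F_\alpha)$ and $u_+:=\exp(\epsilon\sum E_\alpha)$. Take $y=u_-u_+s$, $y'=su_-$ and $y''=u_+$. By \eqref{pert}, each germ is an affine function of $\eta$ plus $\epsilon^2\Xi(\eta)+O(\epsilon^3)$, where
\[
\Xi(\eta)=\sum_{\alpha>0}\chi_\alpha(\alpha(\eta))\,\alpha^\vee,\qquad
\chi_\alpha(z)=\frac{1}{s^\alpha e^z-1}\quad\textup{resp.}\quad\chi_\alpha(z)=\frac{e^z}{s^\alpha-1}.
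\]
The functions $\chi_\alpha''\circ\alpha$ are linearly independent, because their polar hyperplanes, resp. their exponents, are distinct. For the same reason $\Xi$ is not a polynomial.

Suppose that $P\Xi=0$, and view $P$ as a quadratic form on $\ft^*$. Then $P(\alpha)=0$ for all roots $\alpha$. The sum of the simple roots along a path in the Dynkin diagram is a root. Induction on the length of the path shows that the polarisation of $P$ vanishes on every pair of simple roots, so $P=0$.

Thus $\Xi$ satisfies (ii) and (iii) of Definition \ref{2-5}, and so do both germs for small $\epsilon\not=0$. To obtain (i) as well, replace $y$ by $y\exp\eta_0$ and $y''$ by $\exp(\eta_0)y''\exp(-\eta_0)$, with $\eta_0$ small and generic.
\end{proof}

\section{Twist flows on graph connections}\label{4}
We return to the moduli space $X=X_{\mathbf{C}}$ from \S\ref{1-1}, and attach a commuting family to each curve on $\Sigma$.

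\subsection{}\label{4-1}
We use standard generators of $\pi$, with relation
\[
[a_1,b_1]\cdots[a_g,b_g]\,d_1\cdots d_n=1.
\]
The generators other than $d_n$ are the edges of the graph. An infinitesimal deformation of $\rho\in G^E$ is a cocycle, that is, a map $u:\pi\rightarrow\fg$ with
\[
u(\gamma\delta)=u(\gamma)+\rho(\gamma)u(\delta).
\]
The coboundary of $v\in\fg$ is $\gamma\mapsto v-\rho(\gamma)v$.

We say that $u$ is {\it null on $\gamma$} if $u(\gamma)\perp\fg^{\rho(\gamma)}$, or equivalently if $u$ agrees with a coboundary on $\gamma$. This only depends on the cohomology class of $u$ and on the conjugacy class of $\gamma^{\pm1}$. The tangent space of $X$ at $[\rho]$ consists of the classes of the cocycles which are null on $d_1,\ldots,d_n$.

\subsection{}\label{4-2}
Let $\gamma$ be a curve whose holonomy at $x=[\rho]$ is regular semisimple, and put $\theta_\gamma:=\theta(\rho(\gamma))$ near $x$. Then $d\theta_\gamma(u)=0$ if and only if $u$ is null on $\gamma$.

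Conjugate $\rho$ so that $\rho(\gamma)=\exp\theta_\gamma\in T$. For $t\in T$ let $\Phi_t[\rho]$ be obtained by cutting the flat bundle along $\gamma$ and regluing it with $t$. We use Goldman's theorem \cite{G2} (see also \cite{FR,AR} for surfaces with boundary): $\theta_\gamma$ is a commuting family, and with suitable sign conventions its flows are
\[
\phi^\gamma_\eta=\Phi_{\exp\eta}.
\]

The Dehn twist $\tau_\gamma$ acts by regluing with the holonomy $\rho(\gamma)$ itself. With $\lambda:=\exp\theta_\gamma$ and $\psi_s$ as in \S\ref{2-4}, this gives the identity of germs at $x$
\begin{equation}\label{dehn}
\tau_\gamma^m=\Phi_{\lambda(x)^m}\circ\psi_m\qquad (m\in\mathbb{Z}).
\end{equation}

\subsection{}\label{4-3}
If $g\geq 1$, we call a curve {\it admissible} when it is nonseparating, and we call two curves {\it adjacent} when their geometric intersection number is one. An adjacent pair $(\gamma,\delta)$ equals $(a_1,b_1)$ for some system of standard generators. The flows of $\gamma$ replace $\rho(\delta)$ by $\rho(\delta)t$.

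If $g=0$, we call a curve admissible when it has at least two boundary components on either side, and we call two curves adjacent when their geometric intersection number is two. An adjacent pair fills a four-holed sphere with boundary loops satisfying $f_1f_2f_3f_4=1$, in which $\gamma=f_1f_2$ and $\delta=f_2f_3$. The flows of $\gamma$ replace $\rho(\delta)$ by $\rho(f_2)t\rho(f_3)t^{-1}$.

\section{Conditions for density}\label{5}
In this section we assume that we are in one of the cases (a)--(c) of Theorem \ref{1-3}, and we check the hypotheses of Proposition \ref{2-6}.

\subsection{}\label{5-1}
The result is as follows.
\begin{prop}
There are a finite set $\mathcal{C}$ of at least two admissible curves, connected under adjacency, and a dense Zariski open set $X'\subseteq X$ with the following property. At every point of $X'$ the curves in $\mathcal{C}$ have regular semisimple holonomy, and the $\theta_\gamma$ \textup{(}$\gamma\in\mathcal{C}$\textup{)} satisfy \textup{(A)} and \textup{(B)}.
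\end{prop}
The proof is completed in \S\ref{5-7}.

\subsection{}\label{5-2}
Let $\mathcal{R}$ be $\mathcal{R}_{\mathbf{C}}$ in case (a), $G^E$ in case (b), and the irreducible part of $\mathcal{R}_{\mathbf{C}}$ in case (c). A property is {\it generic} if it holds on a dense Zariski open subset of $\mathcal{R}$.

In case (c) the variety $\mathcal{R}$ is irreducible \cite{IIS}. In case (a) we use that, for $Z$ the centre of $G$, the variety of representations in $G/Z$ of a closed surface group of genus at least two has exactly $\#Z$ irreducible components \cite{Li,LS}. Every element of $G$ is a commutator \cite{Ree}, so these components are the images of the $\mathcal{R}_{\{z\}}$ ($z\in Z$).

The conditions considered below are Zariski open, and they are unchanged when $\rho$ is multiplied by a homomorphism $\pi\rightarrow Z$. So in all three cases such a condition is generic as soon as it holds at one point of $\mathcal{R}$.

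\subsection{}\label{5-3}
We begin with condition (B).
\begin{lem}
Let $\gamma,\delta$ be adjacent. For generic $\rho$ their holonomies are regular semisimple and $\Theta_{\gamma\delta}$ is nondegenerate.
\end{lem}
\begin{proof}
The condition is Zariski open by \S\ref{2-5} and \S\ref{3-3}. In cases (a) and (b) the holonomies of $(a_1,b_1)$, resp. $(f_1,f_2,f_3)$, can be prescribed freely. In case (a) this uses $g\geq 2$ and the surjectivity of the commutator map. Take $\rho(\gamma)\in T$ regular, and take $\rho(b_1)=y$, resp. $\rho(f_2)=y'$ and $\rho(f_3)=y''$, as in Proposition \ref{3-4}. By \S\ref{4-3} this point has the required property.

Consider case (c). Extend $\gamma$ and the admissible curves among the $f_i$ to a pants decomposition. The traces along its curves are algebraically independent on $\mathcal{R}$. Indeed, for generic values each pair of pants has an irreducible representation with the given boundary traces, and these representations can be glued.

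Let $\rho(\gamma)$ be diagonal with trace $z\not=\pm2$, and put $z_i:=\textup{tr}\,\rho(f_i)$. Write $\rho(f_2)=(y'_{ij})$ and $\rho(f_3)=(y''_{ij})$, and identify $\ft$ with $\mathbb{C}$. Then
\[
2\cosh\Theta_{\gamma\delta}(\eta)=p+q_+e^{2\eta}+q_-e^{-2\eta},\qquad q_+=y'_{21}y''_{12},\quad q_-=y'_{12}y''_{21},
\]
with $p$ independent of $\eta$. Computing the traces of $\rho([\gamma,f_2])$ and $\rho([\gamma,f_3])$ gives
\[
q_+q_-=\frac{(z^2+z_1^2+z_2^2-zz_1z_2-4)(z^2+z_3^2+z_4^2-zz_3z_4-4)}{(z^2-4)^2}.
\]
As $n\geq 5$, at least one $z_i$ is a free variable. Hence $q_+q_-\notin\{0,1\}$ for generic $\rho$.

If $\Theta_{\gamma\delta}$ were a polynomial, it would be affine by comparing orders of growth, and this would force $q_+q_-=1$. So (ii) and (iii) hold. Condition (i) says that $q_+\not=q_-$, which is achieved by applying a suitable $\Phi_t$.
\end{proof}

\subsection{}\label{5-4}
We turn to condition (A). Call a set of curves {\it sufficient at $\rho$} if its members have regular semisimple holonomy, $\fg$ has no nonzero $\rho(\pi)$-invariant vector, and every cocycle which is null on all these curves is a coboundary. In case (a) we only consider cocycles with $u(d_1)=0$.

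A sufficient set has a finite sufficient subset. For a finite set, sufficiency is a Zariski open condition on $\rho$, because cocycles and coboundaries form vector bundles over the locus without invariant vectors.
\begin{lem}
Let $g\geq 1$. There is a connected set of admissible curves which, together with $d_1,\ldots,d_{n-1}$, is sufficient at some $\rho\in\mathcal{R}$.
\end{lem}
\begin{proof}
Let $e$ be an edge other than $a_1,b_1$. The loops $e$ and $b_1$ span a pair of pants, so for one choice of $\bar{e}\in\{e,e^{-1}\}$ the element $\bar{e}b_1$ is a curve. The Dehn twist along $a_j$ maps $b_j$ to $b_ja_j$ and fixes the other generators. Hence
\begin{equation}\label{curves}
a_j,\qquad b_ja_j^m,\qquad \bar{e}b_1a_1^m\qquad\quad (m\in\mathbb{Z})
\end{equation}
are curves. Such a curve is adjacent to $a_j$ when its word contains $b_j^{\pm1}$. So they are admissible, and they form a connected set since $\bar{b}_jb_1$ is adjacent to both $a_1$ and $a_j$.

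Let $w$ be a Coxeter lift. Put $\rho(b_1)=w$ and $\rho(\bar{b}_j)=t_0w^{-1}$ for $j\geq 2$, with $t_0\in T$ regular. Let all $\rho(a_j)$ and all $\rho(d_l)$ with $l<n$ be generators of $T$. In case (a) we must also prescribe the central value of $\prod_j[\rho(a_j),\rho(b_j)]$. As a function of the $\rho(a_j)$ this product is a homomorphism $T^g\rightarrow T$ which is surjective on each factor. Since $g\geq 2$, each component of a fibre maps onto each factor. A very general point of the fibre therefore consists of generators.

The holonomies of $a_j$, $d_l$ ($l<n$) and $\bar{b}_jb_1$ are regular elements of $T$. Those of $b_ja_j^m$, and of $\bar{e}b_1a_1^m$ with $e=a_j$ or $e=d_l$, are Coxeter lifts. From \eqref{curves} we keep only these curves, which still form a connected set. There are no invariant vectors, since $\fg^T=\ft$ and $\ft^w=0$.

Let $u$ be null on the curves just listed. Subtracting a coboundary, we may assume that $u(a_1)=0$. Then $u(\delta a_1^m)=u(\delta)$ for all $\delta\in\pi$. Lemma \ref{3-2}(a) shows that $u(b_1)$ and $u(\bar{e}b_1)$ lie in $\ft$, for $e=a_j$ and $e=d_l$. As $\rho(\pi)$ preserves $\ft$, we get $u(e)\in\ft$. Since $u$ is null on $e$, it follows that $u(e)=0$.

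Lemma \ref{3-2}(a) now also gives $u(b_j)\in\ft$ for all $j$. Subtracting the coboundary of a vector in $\ft$ we achieve $u(b_1)=0$, without changing $u(a_j)$ or $u(d_l)$. Finally $u(\bar{b}_j)=u(\bar{b}_jb_1)$ lies in $\ft$ and is orthogonal to $\fg^{t_0}=\ft$. So $u=0$.
\end{proof}

\subsection{}\label{5-5}
In genus zero the local piece has three edges.
\begin{lem}
Let $g=0$ and $r\geq 2$. There is a finite connected set of admissible curves which is sufficient at generic $\rho$.
\end{lem}
\begin{proof}
First let $n=4$. Put $\gamma:=d_1d_2$ and
\[
\delta_m:=d_2\gamma^md_3\gamma^{-m},\qquad \gamma':=d_1\delta_0d_2\delta_0^{-1}=\gamma\,d_3d_2d_3^{-1}d_2^{-1}.
\]
The $\delta_m$ are the images of $\delta_0$ under the powers of $\tau_\gamma$, and $\gamma'$ is the image of $\gamma$ under a Dehn twist along $\delta_0$. So these are curves, each $\delta_m$ is adjacent to $\gamma$, and $\gamma'$ is adjacent to $\delta_0$.

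Define $\rho$ by $\rho(\gamma)=t$, $\rho(d_2)=w^2$ and $\rho(d_3)=w^{-1}$, with $t$ a generator and $w$ a lift of $c$. Then $\rho(\gamma')=t$, and $\rho(\delta_m)=y_m$ is a Coxeter lift. There are no invariant vectors.

Let $u$ be null on all these curves. We may assume that $u(\gamma)=0$, and then
\[
u(\delta_m)=u(d_2)+w^2t^mu(d_3).
\]
By Lemma \ref{3-2}(b), $u(d_2)$ and $u(d_3)$ lie in $\ft$. Subtracting the coboundary of a vector in $\ft$, we achieve $u(d_3)=0$. Now $u(\gamma')=(c^{-1}-1)u(d_2)$ lies in $\ft$ and is orthogonal to $\ft$. Hence $u=0$. By \S\ref{5-4} this proves the lemma for $n=4$.

For general $n$ apply this result to the four-holed spheres with fundamental groups $\langle d_i,d_{i+1},d_{i+2}\rangle$, $1\leq i\leq n-3$. The resulting sets of curves, with the $d_id_{i+1}$ included, have a connected union. If $\rho$ is generic and $u$ is null on this union, then on the $i$th subgroup $u$ is the coboundary of some $v_i\in\fg$. The vector $v_i-v_{i+1}$ is fixed by the generic pair $\rho(d_{i+1}),\rho(d_{i+2})$, so it is zero. Thus $u$ is a coboundary.
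\end{proof}

\subsection{}\label{5-6}
Let $g=0$ and $G=\SL_2$. The coordinate ring of the character variety is generated by the traces of finitely many curves, see \cite[Thm. 1.1]{CM}. The boundary traces are constant on $X$. Hence finitely many admissible curves satisfy (A) at all points of $X$ where their traces differ from $\pm2$.

They lie in a finite connected set, because the set of all admissible curves is connected. To see this, note that the curves $d_id_{i+1}$ lie in one component. This component is preserved by the half twists along these curves, hence by all orientation preserving homeomorphisms of $\Sigma$. Every admissible curve is the image of some $d_1\cdots d_j$ with $2\leq j\leq n-2$, and the latter is adjacent to $d_jd_{j+1}$.

\subsection{}\label{5-7}
We can now put the pieces together.
\begin{proof}[Proof of Proposition \ref{5-1}]
By \S\ref{5-4}--\S\ref{5-6} and the description of the tangent space in \S\ref{4-1}, there is a finite connected set $\mathcal{C}$, which we may take to have at least two elements, satisfying (A) for generic $\rho$. By Lemma \ref{5-3} it also satisfies (B) for generic $\rho$. This proves the proposition in cases (a) and (c).

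In case (b) we have obtained a dense open subset of $G^E$. By the theorem on fibre dimensions, it is dense in $\mathcal{R}_{\mathbf{C}}$ for all $\mathbf{C}$ outside a proper Zariski closed set. This is the closed set meant in Theorem \ref{1-3}(b).
\end{proof}

\section{Differential invariants}\label{6}
In this section we pass from Dehn twists to Hamiltonian flows, and deduce the results on complex moduli spaces. We keep $\mathcal{C}$ and $X'$ from Proposition \ref{5-1}.

\subsection{}\label{6-1}
Both factors in \eqref{dehn} turn out to preserve the invariants of $\tau_\gamma$.
\begin{lem}
Let $\gamma\in\mathcal{C}$ and let $F$ be a $\tau_\gamma$-invariant differential function. Near every point of $X'$, the function $F$ is annihilated by the prolonged Hamiltonian vector fields of $Q_\gamma$ and of the components of $\theta_\gamma$.
\end{lem}
\begin{proof}
Let $\widehat{X}$ be a connected component of the finite \'etale cover of $X'$ on which the holonomy along $\gamma$ is diagonalised. The submersion $\lambda:\widehat{X}\rightarrow T$ and the vector fields $\partial_i$ are globally defined on it.

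Let $N$ be the vertical vector field on $J_k\widehat{X}$ whose restriction to the fibre over $x$ is the prolongation of the Hamiltonian field of $Q_\gamma$, centred at $x$. It is holomorphic and commutes with the prolonged $\partial_i$. Its flow $e^{sN}$ is polynomial in $s$ by \S\ref{2-4}. Moving the centre changes $Q_\gamma$ by an affine function of $\theta_\gamma$. It therefore suffices to prove that $NF=0$ and $\partial_iF=0$, and it is enough to do so on some nonempty open set.

The image of $\lambda$ is Zariski open, so $Y:=\lambda^{-1}(T_c)$ is nonempty. Locally $Y$ has the form $\mathbb{R}^r\times\mathbb{C}^{\dim X-r}$. Let $Y_0\subseteq Y$ be the dense subset where $\lambda(x)$ generates a dense subgroup of $T_c$. We work over a small chart meeting $Y$. A holomorphic function which vanishes at the jets lying over $Y_0$, outside a proper analytic subset, is then zero.

We may assume that $F\not=0$. Write
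\[
F(e^{sN}j)=\frac{A(j,s)}{B(j,s)},
\]
with $A$ and $B$ polynomials in $s$ whose coefficients are holomorphic in $j$. Let $j$ lie over $x\in Y_0$, and assume that $B(j,0)$ and the leading coefficients of $A$ and $B$ are nonzero at $j$. Choose $m_\nu\rightarrow\infty$ with $t_\nu:=\lambda(x)^{m_\nu}\rightarrow 1$. By \eqref{dehn},
\[
F(j)=F(\tau_\gamma^{m_\nu}j)=\frac{A(\Phi_{t_\nu}j,m_\nu)}{B(\Phi_{t_\nu}j,m_\nu)}
\]
for large $\nu$. Letting $\nu\rightarrow\infty$, we find that $\deg_sA\leq\deg_sB$ and that
\[
F(j)=\lim_{s\rightarrow\infty}F(e^{sN}j).
\]
The limit is zero or the ratio of the leading coefficients, so it is meromorphic in $j$. The equality therefore holds identically. The limit is invariant under the flow of $N$, hence $NF=0$.

Now \eqref{dehn} gives $F(\Phi_tj)=F(j)$ for all powers $t$ of $\lambda(x)$ close to $1$, and by continuity for all $t\in T_c$ close to $1$. So $\partial_iF$ vanishes at the jets $j$ considered above, and hence identically.
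\end{proof}

\subsection{}\label{6-2}
The main theorem follows.
\begin{proof}[Proof of Theorem \ref{1-3}]
Let $F$ be an invariant differential function on $J_kX$, and let $x\in X'$. The germs at $x$ whose prolonged Hamiltonian field annihilates $F$ form a Lie algebra $\fL$. By Lemma \ref{6-1} it contains $Q_\gamma$ and the components of $\theta_\gamma$, for all $\gamma\in\mathcal{C}$. By Propositions \ref{5-1} and \ref{2-6} it is dense.

At a jet over $x$, the prolonged Hamiltonian field of a function $f$ only depends on the $(k+1)$-jet of $f$ at $x$. Hence, for every $f$, it annihilates $F$ at all jets over $x$ at which $F$ is holomorphic. Since $X'$ is dense, $F$ is symplectic.
\end{proof}

\subsection{}\label{6-3}
Let $g=0$ and $G=\SL_\ell$, and let $\mathcal{B}$ be the configuration space of $n$ ordered points on $\mathbb{P}^1$. Fix the exponents, and let $C_i$ be the regular conjugacy class with the corresponding eigenvalues. We use the following results of Inaba, Iwasaki \& Saito \cite{IIS} for $\ell=2$ and all exponents, and of Inaba \cite{In} for all $\ell$ and generic $\mathbf{C}$.

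The isomonodromy system is birationally an algebraic foliation on a smooth family $\mathcal{M}\rightarrow\mathcal{B}$ of moduli spaces of parabolic connections. The foliation is transverse to the fibres and preserves an algebraic symplectic form on them. The monodromy map is locally constant along the leaves. It restricts to a biholomorphism from a dense open subset of each fibre $\mathcal{M}_b$ onto $X_{\mathbf{C}}$, which is symplectic up to a constant factor.

A {\it rational differential invariant} of the system is a rational function on a bundle $\bigcup_bJ_k\mathcal{M}_b$ which is constant along the prolonged leaves. The transverse Lie algebra of the Galois groupoid consists of the local vector fields on a generic fibre which annihilate all such invariants, see \cite{Ma,Ca}.

\begin{proof}[Proof of Corollary \ref{1-4}]
Restrict a rational differential invariant to a generic fibre, and transport it to $X_{\mathbf{C}}$. The result is a differential function. Following the leaves over loops in $\mathcal{B}$ shows that it is invariant under the pure braid group, and hence under $\Mod(\Sigma)$. It is symplectic by case (c) of Theorem \ref{1-3} for the Garnier systems, and by case (b) for the Schlesinger systems.
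\end{proof}

\section{Compact groups}\label{7}
In this section we prove Theorem \ref{1-5}. The limit argument of \S\ref{6-1} is replaced by Poincar\'e recurrence.

\subsection{}\label{7-1}
Let $\Sigma$ be $\overline{\Sigma}$ with a disc removed. Choose a finite cover $\widetilde{K}=K_0\times K_1\times\cdots\times K_l$ of $K$, with $K_0$ a torus and the other factors simple and simply connected. Up to null sets, $M$ is finitely covered by
\[
\widetilde{M}=M_0\times M_1\times\cdots\times M_l.
\]
Here $M_0=\Hom(\pi,K_0)$, and for $i\geq 1$ the factor $M_i$ consists of the $K_i$-valued points of a moduli space $X_i$ as in case (a) of Theorem \ref{1-3}. The covering is equivariant for $\Mod(\Sigma)\rightarrow\Mod(\overline{\Sigma})$. An invariant inner product on $\mathfrak{k}$ provides symplectic forms and an invariant measure.

Each $M_i$ is a totally real analytic submanifold of $X_i$ of half the real dimension. So $M_i\cap X_i'$ is open and of full measure in $M_i$, and Proposition \ref{2-6} applies to complex valued analytic germs at its points. The tangent spaces of $\widetilde{M}$ have the form
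\begin{equation}\label{tangent}
(H\otimes\fz)\oplus W_1\oplus\cdots\oplus W_l,
\end{equation}
with $W_i$ the tangent space of $M_i$.

For a nonseparating curve $\gamma$ we define $\theta_\gamma$, $\lambda$ and $\Phi_t$ factorwise, so that $Q_\gamma=\sum_{i=0}^lQ_{\gamma,i}$. In the simple factors we normalise $\theta_\gamma$ to lie in the fundamental alcove. Then $\Phi$ is a measure preserving action of the maximal torus $\widetilde{T}$ of $\widetilde{K}$ on an open set of full measure. One may take the set where the holonomy along $\gamma$ is regular and the restriction to $\Sigma\setminus\gamma$ has central centraliser.

All nonseparating curves are equivalent under $\Mod(\Sigma)$, so $\lambda$ is a submersion almost everywhere by Proposition \ref{2-6}. Hence $\lambda(x)$ generates a dense subgroup of $\widetilde{T}$ for almost all $x$.

\subsection{}\label{7-2}
A {\it natural bundle} is a vector bundle associated with the bundle of $k$-jets of charts by a finite dimensional rational representation. Tensor fields and bidifferential operators are sections of natural bundles.
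\begin{prop}
Let $\sigma$ be a $\Mod(\Sigma)$-invariant measurable section of a natural bundle over $\widetilde{M}$. Near almost every point, $\sigma$ agrees almost everywhere with an analytic section. Its Lie derivative vanishes along the Hamiltonian field of every analytic function on a factor $M_i$ with $i\geq 1$, and along that of $Q_{\gamma,0}$ for every nonseparating $\gamma$.
\end{prop}
\begin{proof}
Fix a nonseparating $\gamma$ and a $\widetilde{T}$-invariant norm on the bundle. The flow $\psi_s$ centred at $x$ acts on the fibre over $x$ by $e^{sN_x}$, with $N_x$ nilpotent. By \eqref{dehn},
\[
\|\sigma(\tau_\gamma^mx)\|=\|e^{mN_x}\sigma(x)\|.
\]
By Poincar\'e recurrence, for almost all $x$ the left hand side does not tend to infinity with $m$. Hence $N_x\sigma(x)=0$ almost everywhere.

It follows that for almost all $x$ the function $t\mapsto(\Phi_t)_*^{-1}\sigma(\Phi_tx)$ on $\widetilde{T}$ is invariant under translation by $\lambda(x)$. This translation is ergodic, so the function is essentially constant. Thus each $\Phi_t$ preserves $\sigma$ almost everywhere.

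Let $x$ be a point whose components in the $M_i$ ($i\geq 1$) lie in $X_i'$, and at which all nonseparating curves have regular holonomy. By (A), and since nonseparating curves span the homology, the twist vector fields span the tangent space at $x$. Choose a basis among them, and let $\varphi_{\mathbf{s}}$ be the composition of their flows with times $\mathbf{s}$. By Fubini's theorem there are points $y$, arbitrarily close to $x$, with
\[
\sigma(\varphi_{\mathbf{s}}y)=(\varphi_{\mathbf{s}})_*\sigma(y)
\]
for almost all small $\mathbf{s}$. So near $x$ we may take $\sigma$ to be analytic. As in \S\ref{6-1}, its Lie derivative then vanishes along the Hamiltonian fields of $Q_\gamma$ and of the components of $\theta_\gamma$.

Fix $i\geq 1$. The germs on $M_i$ whose Hamiltonian field preserves $\sigma$ form a Lie algebra. It contains the components of $\theta_\gamma$ belonging to $K_i$. It is stable under $\{Q_\gamma,\cdot\}$, which acts on it as $\{Q_{\gamma,i},\cdot\}$. By Proposition \ref{2-6} it is dense. The value of a Lie derivative at a point only depends on a finite jet of the Hamiltonian, and the argument applies at almost all points near $x$. This proves the statement on $M_i$. The last statement follows from $Q_{\gamma,0}=Q_\gamma-\sum_{i\geq 1}Q_{\gamma,i}$.
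\end{proof}

\subsection{}\label{7-3}
The Hamiltonian field of $Q_{\gamma,0}$ acts on $H\otimes\fz$ through the infinitesimal transvection of $H$ defined by $\gamma$. These transvections span $\mathfrak{sp}(H)$. By Proposition \ref{7-2}, almost every value of an invariant measurable tensor field is therefore fixed by the group
\[
\mathbf{S}:=\textup{Sp}(H)\times\textup{Sp}(W_1)\times\cdots\times\textup{Sp}(W_l),
\]
acting on \eqref{tangent}. We use the first fundamental theorem for the symplectic group \cite{We}, which says that all its invariant tensors are linear combinations of permuted tensor powers of the symplectic form.

\begin{proof}[Proof of Theorem \ref{1-5}\textup{(a)} and \textup{(b)}]
The $\mathbf{S}$-invariant exterior forms on \eqref{tangent} are generated by the symplectic forms of the $W_i$, together with the products of the intersection form on $H$ with symmetric forms on $\fz$. The span of these $2$-forms is the space of values of the $\omega_{\mathbb{B}}$, and it is spanned by those with $\mathbb{B}$ nondegenerate.

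Choose monomials in the $\omega_{\mathbb{B}}$ which form a basis of the $\mathbf{S}$-invariants at one point, and hence at every point. An invariant measurable form on $M$ is a combination of these monomials whose coefficients are invariant measurable functions. The action of $\Mod(\overline{\Sigma})$ on $M$ is ergodic \cite[Thm. 0.1]{PX}, so the coefficients are constant. This proves (a).

The torus $M_0$ acts locally freely on $M$ by multiplication. This embeds $S(H\otimes\fz)$ in the algebra of differential operators, and the operators in $S(H\otimes\fz)^{\textup{Sp}(H)}$ commute with $\Mod(\overline{\Sigma})$.

Conversely, the principal symbol of an invariant operator is an invariant symmetric tensor field. The group $\textup{Sp}(W_i)$ has no symmetric invariants of positive degree, so the symbol takes its values in $S(H\otimes\fz)^{\textup{Sp}(H)}$. It is constant by ergodicity. Subtracting the corresponding operator and using induction on the order gives the first claim of (b). The algebra $S(H\otimes\fz)^{\textup{Sp}(H)}$ is generated by its part of degree two, which is isomorphic to $\Lambda^2\fz$. This gives the second claim.
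\end{proof}

\subsection{}\label{7-4}
A {\it star product} is an associative product $f\star f'=\sum_{j\geq 0}\hbar^jB_j(f,f')$ with bidifferential coefficients $B_j$, such that $B_0(f,f')=ff'$ and the skew part of $B_1$ is a nonzero multiple of the Poisson bracket. What remains is a form of the Groenewold--van Hove obstruction.

\begin{proof}[Proof of Theorem \ref{1-5}\textup{(c)}]
Suppose that all $B_j$ are invariant. By Proposition \ref{7-2} and its proof, they are preserved by all analytic Hamiltonian fields in some Darboux chart. Linear Hamiltonians force their coefficients to be constant. Quadratic Hamiltonians then force each $B_j$ to be a linear combination of the powers $\Pi^k$ of the Poisson bivector, viewed as bidifferential operators.

The expression
\[
\{f,\Pi^k(f',f'')\}-\Pi^k(\{f,f'\},f'')-\Pi^k(f',\{f,f''\})
\]
is homogeneous of order $2k+2$, so it must vanish for each $k$ that occurs. Evaluate it on the exponentials of linear functions $\xi,\xi',\xi''$, and put $p=\{\xi',\xi''\}$, $q=\{\xi,\xi'\}$ and $s=\{\xi,\xi''\}$. These three quantities are algebraically independent, and we obtain
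\[
(q+s)p^k-q(p+s)^k-s(p-q)^k=0.
\]
Setting $p=0$ shows that $k\leq 1$.

Thus $f\star f'=\alpha ff'+\beta\{f,f'\}$ with $\alpha,\beta\in\mathbb{C}[[\hbar]]$ and $\beta\not=0$. By the Leibniz and Jacobi identities,
\[
(f\star f')\star f''-f\star(f'\star f'')=\beta^2\{\{f,f''\},f'\}.
\]
This is not identically zero, which contradicts associativity.
\end{proof}

\end{document}
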